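\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Def}[theorem]{Definition}
\newenvironment{myproof}{\noindent{\sc Proof:}}{\hfill$\Box$\medskip}

\newcommand\E{\mathbb{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cE{\mathcal{E}}
\newcommand\cV{\mathcal{V}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\eps{\varepsilon}
\newcommand\agw{\alpha_{\mathrm{GW}}}
\newcommand\otilde{\widetilde{O}}
\newcommand\maxcut{\textsc{MaxCut}\xspace}
\newcommand\Round{\textsc{Round}\xspace}
\newcommand\Vote{\textsc{Walk-and-vote}\xspace}
\newcommand\Sparsify{\textsc{Sparsify}\xspace}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}

\title{Random Walks Attain the Goemans--Williamson Ratio for {\sc MaxCut}}
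\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a combinatorial algorithm for \maxcut with approximation ratio $\agw-\eps$ for every constant $\eps>0$, where $\agw=0.878\ldots$ is the Goemans--Williamson constant. Its expected running time is $O(m+n\log n)$ on graphs with $n$ vertices and $m$ edges. The random walk algorithm of Kale and Seshadhri takes time $\otilde(n^b)$ with $b>1.5$, and its guarantee never exceeds $0.6142\ldots$. Our time bound also improves on those known for algorithms based on semidefinite programming.

In our algorithm, signed tokens perform branching random walks, opposite tokens annihilate, and a vertex that has seen heavy traffic removes a fraction of the tokens that reach it. Each vertex then picks its side by a majority vote. On graphs of bounded degree the process takes $O(\log n)$ rounds of communication between neighbors, which is optimal.
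\end{abstract}

\section{Introduction}

Let $G$ be a graph with $n$ vertices, $m$ edges and nonnegative edge weights. The \emph{value} of a cut is the fraction of the total weight that crosses it, and $\maxcut(G)$ denotes the largest value of a cut. A random cut has expected value $1/2$. Goemans and Williamson~\cite{GW95} used semidefinite programming (SDP) to obtain the approximation ratio
\[
\agw=\min_{-1\le\rho<1}\frac{\arccos(\rho)/\pi}{(1-\rho)/2}=0.878\ldots
\]
Any larger constant is NP-hard under the Unique Games Conjecture~\cite{KKMO07,MOO10}, and a recent preprint proves this without the conjecture~\cite{Ope26}. Arora and Kale~\cite{AK07} showed how to reach $\agw-\eps$ in near-linear time\footnote{The notation $\otilde$ hides polylogarithmic factors.} using matrix exponentials.

How much of this machinery is needed? Trevisan~\cite{Tre12} obtained the ratio $0.531$ from eigenvectors alone, and Soto~\cite{Sot15} sharpened the analysis to $0.6142$. Trevisan asked whether $1/2$ can be beaten by a \emph{combinatorial} algorithm, and Kale and Seshadhri~\cite{KS11} showed that it can. Their algorithm compares the numbers of even and odd random walks between vertices. For each $b>1.5$ it beats $1/2$ by a constant in time $\otilde(n^b)$. The ratio is $0.5051$ for $b=1.6$ and $0.5155$ for $b=2$, and it tends to Soto's bound as $b$ grows. Thus combinatorial algorithms have trailed SDP in both ratio and running time.

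\subsection{Our contributions}

1. We close both gaps with one algorithm.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a combinatorial algorithm that runs in expected time $O(m+n\log n)$ and outputs a cut of expected value at least $(\agw-\eps)\maxcut(G)$.
\end{theorem}

By the hardness results above, $\agw$ cannot be replaced by a larger constant unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The running time is linear whenever $m\ge n\log n$. As far as we know, the bound $O(m+n\log n)$ was not previously available for any constant ratio above $1/2$, by any method.

Time is measured on a word RAM with $\Theta(\log n)$-bit words. Weights are integers that fit in $O(1)$ words, and a random word costs unit time. We save one logarithm by table lookup. An implementation that handles one token at a time takes expected time $O(m)+\poly(1/\eps)\,n\log^2n$. Keeping the best of a constant number of runs gives the same guarantee with probability $0.99$.

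The word ``combinatorial'' has no formal definition, and we use it as in~\cite{KS11}. The algorithm moves tokens along randomly chosen edges and keeps integer counters. It computes no eigenvector, matrix exponential or Gaussian projection. The \emph{expected} token counts do obey a linear recurrence, as the walks of~\cite{KS11} do, and our analysis uses this together with SDP duality.

\medskip\noindent
2. The token process needs no global coordination, and its number of rounds is optimal. Consider anonymous vertices that know $n$, have private randomness, and exchange messages with their neighbors in synchronous rounds.

\begin{theorem}\label{thm:rounds}
Fix $d$ and $\eps>0$. On graphs of maximum degree at most $d$ without isolated vertices, the expected ratio $\agw-\eps$ is attained in $O(\log n)$ rounds, with an expected average of $O(\log n)$ bits per edge and round. Conversely, for every $\delta>0$ there is a $d$ such that ratio $1/2+\delta$ on $d$-regular graphs requires $\Omega(\log n)$ rounds, even with unbounded messages.
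\end{theorem}

The second half follows from a standard girth argument in the style of Linial~\cite{Lin92}.

\subsection{Related work}

Klein and Lu~\cite{KL96} treated the \maxcut SDP as a packing problem and solved it approximately in time $\otilde(nm)$. The near-linear solvers of Arora and Kale~\cite{AK07} and Lee and Padmanabhan~\cite{LP19} use matrix multiplicative weights; see also the rank-one sketch of Carmon, Duchi, Sidford and Tian~\cite{CDST19}. These methods make at least logarithmically many dual updates and apply a matrix exponential for each, so their bounds carry several logarithmic factors. We interleave the dual updates with the steps of the walks.

Random walks also give sublinear-time tests for the value of the maximum cut, on expanders~\cite{PY23} and on general graphs that are bipartite or very nearly so~\cite{FR26,Yos26}. Fei and Rubinfeld~\cite{FR26} likewise use the SDP only in the analysis. These tests do not output a cut. In the distributed setting, ratio $1-\eps$ is possible if messages and local computation are unrestricted~\cite{CLS17}.

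Several of our ingredients are borrowed. Walks that flip a sign at every edge come from~\cite{KS11}. Annihilation of signed walkers is used in quantum Monte Carlo~\cite{BTA09}, and dealing tokens cyclically to neighbors is the rotor-router rule~\cite{CS06}. Prices that rise with load are standard for packing problems~\cite{KL96,GK07}. Running independent copies of a process and inspecting each only once is the sketch switching method of Ben-Eliezer, Jayaram, Woodruff and Yogev~\cite{BJWY20}. The reduction to bounded degree is Trevisan's~\cite{Tre01,Tre12}, and the table lookup is the method of four Russians~\cite{ADKF70}.

\section{Algorithm Overview and Intuition}

Give a random walker a sign that flips whenever it crosses an edge. If the graph has a large cut, then walkers from a common source tend to be positive on one side and negative on the other. This bias decays exponentially with the length of the walk, and independent walks need polynomially many samples to see it. We instead let the walkers multiply, and let opposite walkers at the same vertex annihilate. Patterns of signs that cut many edges then grow, while others cancel.

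Left alone, the fastest-growing pattern would drown out all others, even if it lives on a tiny part of the graph. So each vertex keeps a \emph{load}, the accumulated square of its token count, and charges a \emph{toll}: it removes a fraction of its tokens that increases with the load. Tolls rise until nothing grows any more. Then all tolls are lowered by one notch, and a new phase begins. There is a constant number of phases, each of $O(\log n)$ rounds. Throughout, each vertex adds up the signs of some of the tokens it sees, and the sign of this tally determines its side.

The analysis is primal-dual. At the end of a phase nothing grows, so the tolls give a nearly feasible dual solution of the SDP. Tokens that multiply in spite of high tolls must disagree across many edges, so the covariance matrix of the tallies is a primal solution of about the same value. Finally, the tallies are nearly Gaussian, so their signs behave like hyperplane rounding.

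There are two obstacles, both caused by changing the tolls while the walks are under way. First, a product of different matrices can be small even though each has a large eigenvalue. We overcome this by showing that it cannot happen when tolls only rise (Claim~\ref{clm:growth}). Second, the tolls depend on the tokens, so they might happen to cancel a pattern that ought to grow. We therefore run $O(\log n)$ independent \emph{colors} of tokens under the same tolls, and discard a color as soon as it has influenced them. An average vertex holds $O(1)$ tokens of each color, so all its tokens fit into $O(1)$ machine words.

\section{The Token Process}\label{sec:process}

Until Section~\ref{sec:general}, the input is an unweighted loopless multigraph $H=(V,E)$ with $n$ vertices and maximum degree at most $d$. Every vertex has $d$ \emph{ports}. Each incident edge occupies one, and the others are idle. The accuracy is governed by a parameter $Q\ge32$. Both $d$ and $Q$ are powers of two. We set
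\[
R=Q^2,\qquad T=8Q\lceil\ln(ndQ)\rceil,\qquad K=d^2QT,\qquad L=K(R+Q),\qquad b=400\,d^6Q^2 .
\]
There are $R$ phases of $T$ rounds each. A toll rises by one notch for every $K$ units of load.

\begin{Def}[Pass rate]
For an integer $j$, let $h(j)=\min\{1,\max\{0,1-j/Q\}\}$. In phase $r$, a vertex with load $\ell$ has \emph{pass rate} $\beta_r(\ell)=h(\lceil\ell/K\rceil-r)$ and \emph{toll} $1-\beta_r(\ell)$.
\end{Def}

A token has a color and a sign $\pm1$. Whenever two tokens of the same color and opposite signs are at the same vertex, both disappear. The \emph{count} of a color at a vertex is the sum of the signs of its tokens there. Different colors use independent randomness.

\begin{center}
\fbox{\begin{minipage}{0.95\columnwidth}
\Vote\qquad{\bf Input:} Graph $H$.\qquad{\bf Parameters:} $d,Q$.
\begin{enumerate}\itemsep0pt
\item Every vertex $v$ sets its load $\ell_v$ and its tally $z_v$ to $0$.
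\item For $r=1,\dots,R$:
\begin{enumerate}\itemsep0pt
\item Start with no tokens and $2bT$ new colors. For each $t\le T$, designate $b$ of them as \emph{probes due in round $t$} and $b$ as \emph{voters due in round $t$}.
\item For $t=1,\dots,T$, run $\Round(r,t)$ at all vertices in parallel.
\end{enumerate}
\item Every vertex $v$ adds $b(L-\ell_v)$ independent random signs to $z_v$.
\item Output the cut defined by $\{v:z_v>0\}$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{center}
\fbox{\begin{minipage}{0.95\columnwidth}
$\Round(r,t)$ at vertex $v$
\begin{enumerate}\itemsep0pt
\item \emph{Walk.} Each token stays at $v$ and produces a child of the same color and opposite sign. For each color, deal the children to the ports cyclically, starting at a uniformly random port. A child crosses the edge at its port, or vanishes if the port is idle.
\item \emph{Probe.} Let $s$ be the average squared count at $v$ of the $b$ probes due in round $t$. Raise $\ell_v$ to the least integer $\ell\ge\ell_v$ with $\ell-\ell_v\ge\beta_r(\ell)^2s$. Let $\beta=\beta_r(\ell)$.
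\item \emph{Thin.} For each remaining color, if $v$ has $k$ tokens, keep $\lfloor\beta k+i/Q\rfloor$ of them, where $i$ is uniform in $\{0,\dots,Q-1\}$. Then add one token of that color with a random sign.
\item \emph{Vote.} Add the counts of the $b$ voters due in round $t$ to $z_v$. Discard the $2b$ colors due in round $t$.
\end{enumerate}
\end{minipage}}
\end{center}

Since $\beta_r(K(r+Q))=0$, loads never exceed $L$. Let $\Delta$ be the increase of the load in Step 2. If $\Delta>0$, minimality gives $\Delta-1<\beta_r(\ell-1)^2s\le(\beta+1/Q)^2s$. So in all cases
\begin{equation}\label{eq:delta}
0\ \le\ \Delta-\beta^2s\ \le\ 1+3s/Q .
\end{equation}

Let $\sdp(H)$ be the maximum of $\sum_{uv\in E}(1-X_{uv})/2$ over positive semidefinite matrices $X$ with unit diagonal. It is at least the number of edges in any cut. Our two performance bounds are as follows.

\begin{Lem}\label{lem:quality}
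The expected number of edges cut by \Vote is at least $\agw\sdp(H)-O(dn/Q)$, where the implied constant is absolute.
\end{Lem}

\begin{Lem}\label{lem:time}
For constant $d$ and $Q$, \Vote can be implemented in expected time $O(n\log n)$.
\end{Lem}

These are proved in Sections~\ref{sec:dual} and~\ref{sec:general}, respectively. The rest of this section establishes the facts about tokens that both proofs need. Let $A$ be the adjacency matrix of $H$, and put
\[
M=-A/d,\qquad W=I+M .
\]
Then $M$ has zero diagonal, its rows have absolute sum at most $1$, and $0\preceq W\preceq2I$. We call a random variable $Z$ \emph{$\nu$-subgaussian} if $\E e^{\theta Z}\le e^{\theta^2\nu/2}$ for all real $\theta$. This implies $\E Z^4\le16\nu^2$. By Azuma's argument, a sum of martingale differences bounded in absolute value by constants $c_i$ is $(\sum_ic_i^2)$-subgaussian.

\subsection{One color under fixed tolls}\label{sec:fixed}

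Fix diagonal matrices $B_1,\dots,B_T$ with entries in $\{0,1/Q,\dots,1\}$. Run a single color through Steps 1 and 3 for $T$ rounds, using the pass rate $\beta_t(v)=B_t(v,v)$ at $v$ in round $t$. We write $\av{\cdot}$ for expectation in this process. Let $x_t$ and $y_t$ be the vectors of counts after Steps 1 and 3 of round $t$. Then $y_0=0$ and
\begin{equation}\label{eq:process}
x_t=Wy_{t-1}+\zeta_t,\qquad y_t=B_tx_t+\xi_t ,
\end{equation}
where the noise terms have the following properties.
\begin{itemize}
\item We have $\zeta_t=\sum_u\zeta_t^u$, where $\zeta_t^u$ is the error made when $u$ deals. Given the past, these vectors are independent with mean zero. Each port receives its share up to an error below $1$, so $|\zeta_t^u(v)|\le A_{uv}$. In particular, $\av{\zeta_t(v)^2}\le d^2$.
\item The entry $\xi_t(v)$ is an unbiased rounding error plus an independent sign. Given the past and $x_t$, these entries are independent, with mean zero, absolute value at most $2$, and second moment in $[1,2]$.
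\end{itemize}
Define $Y_t=\av{y_ty_t^\top}$ and $\sigma_t(v)^2=\av{x_t(v)^2}$. Note that $\sigma_t$ depends only on $B_1,\dots,B_{t-1}$. From~\eqref{eq:process},
\begin{equation}\label{eq:second}
\sum_v\sigma_t(v)^2\le4\tr Y_{t-1}+d^2n,\qquad
1\le Y_t(v,v)-\beta_t(v)^2\sigma_t(v)^2\le2 .
\end{equation}
For $k\le t$ let $\Phi_{k,t}=(B_tW)(B_{t-1}W)\cdots(B_{k+1}W)$, with $\Phi_{t,t}=I$.

\begin{claim}\label{clm:moments}
We have $Y_t\succeq\sum_{k=1}^t\Phi_{k,t}\Phi_{k,t}^\top$. For every vector $a$, the variable $a^\top y_t$ is $(5d^2\,a^\top Y_ta)$-subgaussian. The variable $x_t(v)$ is $5d^2(\sigma_t(v)^2+1)$-subgaussian.
\end{claim}

\begin{myproof}
Let $a_k=\Phi_{k,t}^\top a$. Unrolling~\eqref{eq:process} gives
\[
a^\top y_t=\sum_{k=1}^t\Big(\sum_ua_k^\top B_k\zeta_k^u+\sum_va_k(v)\xi_k(v)\Big).
\]
In this order the terms are martingale differences. They are orthogonal, so $a^\top Y_ta\ge\sum_k\|a_k\|^2$, which is the first assertion. The two kinds of terms are bounded by $\sum_vA_{uv}|a_k(v)|$ and $2|a_k(v)|$, respectively. Since $\|A\|\le d$, the squares of these bounds sum to at most $(d^2+4)\sum_k\|a_k\|^2\le5d^2\,a^\top Y_ta$.

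For the last assertion, write $x_t(v)=a^\top y_{t-1}+\sum_u\zeta_t^u(v)$, where $a$ is the $v$th column of $W$. Here $a^\top Y_{t-1}a\le\sigma_t(v)^2$, and the new terms add $\sum_uA_{uv}^2\le d^2$ to the sum of squared bounds.
\end{myproof}

The next claim says that tokens which survive tolls must disagree across edges.

\begin{claim}\label{clm:energy}
$\displaystyle\sum_{t=1}^T\tr(MY_t)\ \ge\ \sum_{t=1}^T\sum_v\beta_t(v)(1-\beta_t(v))\,\sigma_t(v)^2-3d^2nT$.
\end{claim}

\begin{myproof}
The conditional mean of $y_t$ given $y_{t-1}$ is $B_tWy_{t-1}$. Hence
\[
\av{y_t^\top Wy_{t-1}}=\sum_v\beta_t(v)\av{(Wy_{t-1})(v)^2}\ge\sum_v\beta_t(v)\sigma_t(v)^2-d^2n .
\]
Since $W\succeq0$, the left side is at most $\frac12\tr(WY_t)+\frac12\tr(WY_{t-1})$. Summing over $t$, and using $Y_0=0$ and $\tr(WY_T)\ge0$, we get
\[
\sum_t\tr(WY_t)\ge\sum_{t,v}\beta_t(v)\sigma_t(v)^2-d^2nT .
\]
By~\eqref{eq:second}, $\sum_t\tr Y_t\le\sum_{t,v}\beta_t(v)^2\sigma_t(v)^2+2nT$. Subtracting gives the claim.
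\end{myproof}

If the tolls only rise and the final tolls still permit growth, then the process must have grown all along.

\begin{claim}\label{clm:growth}
Suppose $B_1\succeq\cdots\succeq B_T$, and let $\mu$ be the largest eigenvalue of $B_T^{1/2}WB_T^{1/2}$. Then $\tr Y_T\ge\mu^{2T}/4$.
\end{claim}

\begin{myproof}
Assume $\mu>0$. Put $N_t=W^{1/2}B_tW^{1/2}$. Then $N_1\succeq\cdots\succeq N_T\succeq0$, and the largest eigenvalue of $N_T$ is $\mu$.

Suppose $N\succeq0$ and $w\ne0$ satisfy $w^\top Nw\ge\mu\|w\|^2$. By Cauchy--Schwarz, the numbers $m_j=w^\top N^jw$ satisfy $m_3/m_2\ge m_2/m_1\ge m_1/m_0\ge\mu$. So $w'=Nw$ satisfies $\|w'\|\ge\mu\|w\|$ and $w'^\top Nw'\ge\mu\|w'\|^2$. The latter inequality remains true if $N$ is replaced by a larger matrix.

Start from a top eigenvector of $N_T$ and apply this observation to $N_T,N_{T-1},\dots,N_1$, that is, backwards in time. We obtain $\|N_1\cdots N_T\|\ge\mu^T$. The transpose of this product is $W^{1/2}\Phi_{1,T}B_1W^{1/2}$, so $\|\Phi_{1,T}\|\ge\mu^T/2$. By Claim~\ref{clm:moments}, $\tr Y_T\ge\|\Phi_{1,T}\|^2$.
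\end{myproof}

\subsection{The loads track the variances}\label{sec:track}

We return to the actual algorithm, whose pass rates are random. Think of each color as having its own random string. Let $\cF_{r,t}$ be the $\sigma$-field generated by the strings of all probes that are due in an earlier phase or in rounds $1,\dots,t$ of phase $r$. Let $\cF=\cF_{R,T}$. By induction, the loads and pass rates up to round $t$ of phase $r$ are $\cF_{r,t}$-measurable. This has two consequences.
\begin{itemize}
\item[(I1)] Given $\cF_{r,t-1}$, the colors of phase $r$ that are due in round $t$ or later are independent copies of the process of Section~\ref{sec:fixed}, up to and including Step 1 of round $t$.
\item[(I2)] Given $\cF$, all voters are independent copies of that process, each with the pass rates of its phase.
\end{itemize}
Write $\beta_{r,t}(v)$ for the realized pass rates and $\Delta_{r,t}(v)$ for the load increments. Let $Y_{r,t}$ and $\sigma_{r,t}$ be the quantities of Section~\ref{sec:fixed} for these pass rates. Define
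\[
X=\sum_{r,t}Y_{r,t},\qquad e_{r,t}(v)=|Y_{r,t}(v,v)-\Delta_{r,t}(v)| .
\]
We drop the indices $r,t,v$ when summing over all three. We will often use $d^2nRT=nRK/Q\le nL/Q$.

\begin{Lem}\label{lem:track}
$\E\sum e\le48nL/Q$ and $\E\tr X\le3nL$.
\end{Lem}

\begin{myproof}
Fix $r,t,v$, and let $s$ be the average computed in Step 2. By (I1), given $\cF_{r,t-1}$, it is an average of $b$ independent variables with mean $\sigma^2$. By Claim~\ref{clm:moments}, each has second moment at most $400d^4(\sigma^2+1)^2$. Our choice of $b$ gives
\[
\E\big[\,|s-\sigma^2|\ \big|\ \cF_{r,t-1}\big]\le(\sigma^2+1)/Q .
\]
By~\eqref{eq:delta} and~\eqref{eq:second}, whatever pass rate is chosen, $e\le3+|s-\sigma^2|+3s/Q$. Therefore $\E[e\mid\cF_{r,t-1}]\le4+4\sigma^2/Q$.

Let $\cE=\E\sum e$ and $\cV=\E\sum\sigma^2$. Both are finite, because the counts are bounded. We have just shown that $\cE\le4nL/Q+4\cV/Q$. The increments at a vertex sum to at most $L$, so $\E\tr X\le nL+\cE$. By~\eqref{eq:second},
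\[
\cV\le4\,\E\tr X+d^2nRT\le5nL+4\cE .
\]
Thus $\cE\le24nL/Q+16\cE/Q$. Both assertions follow since $Q\ge32$.
\end{myproof}

\section{Tolls and the Value of the Cut}\label{sec:dual}

Let $\gamma\in[0,1]$ be the maximum of $\tr(MC)/n$ over positive semidefinite matrices $C$ with unit diagonal. Every such $C$ satisfies
\begin{equation}\label{eq:obj}
\sum_{uv\in E}\frac{1-C_{uv}}2=\frac{|E|}2+\frac d4\tr(MC),
\qquad\text{so}\qquad
\sdp(H)=\frac{|E|}2+\frac{dn\gamma}4 .
\end{equation}
In this section all implied constants are absolute. The main step is to show that $X/L$ has a nearly optimal objective value.

\begin{Lem}\label{lem:value}
$\E\tr(MX)\ge nL(\gamma-O(1/Q))$.
\end{Lem}

We first deduce Lemma~\ref{lem:quality} from it. We use the following Berry--Esseen bound~\cite{Ben03}. Let $U_1,\dots,U_b$ be i.i.d.\ in $\mathbb R^2$, with mean zero and identity covariance. Then the probability that $b^{-1/2}\sum_jU_j$ lies in any given convex set differs from its standard Gaussian measure by $O(\E\|U_1\|^3/\sqrt b)$.

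\medskip
\begin{myproof} (of Lemma~\ref{lem:quality})
Condition on $\cF$, and let $\ell_v$ be the final loads. For $j\le b$, let $Z_j$ be the vector obtained by adding the votes of the $j$th voter of every round of every phase, together with $L-\ell_v$ of the final random signs at each $v$. The vector of tallies is $\sum_jZ_j$. By (I2), the $Z_j$ are i.i.d.\ with mean zero and covariance
\[
X'=X+\mathrm{diag}(L-\ell_v).
\]
By Claim~\ref{clm:moments} and independence, $X'\succeq I$, and every $a^\top Z_j$ is $(5d^2\,a^\top X'a)$-subgaussian. Let $\rho$ be the correlation matrix, $\rho_{uv}=X'_{uv}/\sqrt{X'_{uu}X'_{vv}}$.

Fix an edge $uv$. Transform $(Z_j(u),Z_j(v))$ linearly into a vector $U_j$ with identity covariance. The coordinates of $U_j$ are $5d^2$-subgaussian, so $\E[\|U_j\|^3\mid\cF]=O(d^3)=O(\sqrt b/Q)$. The event that $uv$ is cut is a disjoint union of two convex sets. Two centered jointly Gaussian variables with correlation $\rho_{uv}$ have different signs with probability $\arccos(\rho_{uv})/\pi$. Hence
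\begin{equation}\label{eq:edge}
\Pr[uv\text{ is cut}\mid\cF]\ \ge\ \agw\,\frac{1-\rho_{uv}}2-O(1/Q).
\end{equation}

It remains to compare $\rho$ with $X/L$. Let $\delta_v=|X'_{vv}/L-1|=|X_{vv}-\ell_v|/L$. Lemma~\ref{lem:track} gives $\E\sum_v\delta_v\le48n/Q$. For $u\ne v$,
\[
|X_{uv}/L-\rho_{uv}|\ \le\ \big|\sqrt{X'_{uu}X'_{vv}}/L-1\big|\ \le\ \delta_u+\delta_v ,
\]
because a geometric mean of two numbers lies between them. So $\tr(M\rho)\ge\tr(MX)/L-2\sum_v\delta_v$. By Lemma~\ref{lem:value}, $\E\tr(M\rho)\ge n(\gamma-O(1/Q))$. Now sum~\eqref{eq:edge} over the at most $dn/2$ edges, take expectations, and apply~\eqref{eq:obj}.
\end{myproof}

\subsection{Proof of Lemma~\ref{lem:value}}

\begin{Def}[Price]
The \emph{price} of a pass rate $\beta$ is $p(\beta)=1/\max\{\beta,1/3\}-1$. We write $P_r(v)=p(\beta_{r,T}(v))$ for the price at $v$ at the end of phase $r$.
\end{Def}

The function $p$ is nonincreasing and $9$-Lipschitz, takes values in $[0,2]$, and satisfies $p(\beta)\beta^2\le\beta(1-\beta)$. We need two claims. The first says that the final prices of each phase bound the SDP value from above.

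\begin{claim}\label{clm:dual}
For every phase $r$, we have $\E\sum_vP_r(v)\ge n(\gamma-4/Q)$.
\end{claim}

\begin{myproof}
Let $B$ be the diagonal matrix of the pass rates $\beta_{r,T}(v)$. Call the phase \emph{stable} if $B^{1/2}WB^{1/2}\preceq(1+1/Q)I$. Within a phase the pass rates never increase. So if the phase is not stable, Claim~\ref{clm:growth} gives
\[
\tr X\ge\tr Y_{r,T}\ge(1+1/Q)^{2T}/4\ge e^{T/Q}/4\ge(ndQ)^8/4 .
\]
We have $L\le2d^2Q^3T\le16nd^3Q^5$. By Lemma~\ref{lem:track} and Markov's inequality, the phase fails to be stable with probability at most $12nL/(ndQ)^8\le192/Q^3\le1/Q$.

Suppose the phase is stable. Let $U=\{v:B(v,v)\ge1/3\}$, and let a subscript $U$ denote the principal submatrix. Then $W_U\preceq(1+1/Q)B_U^{-1}$. Let $C$ attain the maximum that defines $\gamma$. Its entries lie in $[-1,1]$, and the entries of $M$ outside $U\times U$ have absolute sum at most $2|V\setminus U|$. Therefore
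\begin{align*}
n\gamma&\le\tr(W_UC_U)-|U|+2|V\setminus U|\\
&\le\sum_{v\in U}\Big(\frac{1+1/Q}{B(v,v)}-1\Big)+2|V\setminus U|
\ \le\ \sum_vP_r(v)+\frac{3n}Q .
\end{align*}
The claim follows because prices are nonnegative and $\gamma\le1$.
\end{myproof}

The second claim says that, in total, each vertex pays for about $K$ units of load at the final price of each phase.

\begin{claim}\label{clm:pay}
For every vertex $v$ and every execution,
\[
\sum_{r,t}p(\beta_{r,t}(v))\,\Delta_{r,t}(v)\ \ge\ K\sum_{r=1}^R\big(P_r(v)-9/Q\big).
\]
\end{claim}

\begin{myproof}
Let $g(j)=p(h(j))$. This function vanishes for $j\le0$, and $0\le g(j)-g(j-1)\le9/Q$. Number the units of load at $v$ in order of arrival, and suppose unit $i$ arrives in phase $r_i$. The round in which it arrives ends with load at least $i$. So this unit contributes to the left side at least
\[
g(\lceil i/K\rceil-r_i)\ \ge\ \sum_{r=r_i}^R\big[g(\lceil i/K\rceil-r)-g(\lceil i/K\rceil-r-1)\big].
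\]
Let $\ell^{(r)}$ be the load at the end of phase $r$. Summing over $i$ and exchanging the sums, the left side is at least
\[
\sum_{r=1}^R\ \sum_{i=1}^{\ell^{(r)}}\big[g(\lceil i/K\rceil-r)-g(\lceil i/K\rceil-r-1)\big].
\]
Fix $r$ and let $j=\lceil\ell^{(r)}/K\rceil$, so that $P_r(v)=g(j-r)$. If $j=0$, then $P_r(v)$ and the inner sum are both zero. Otherwise the terms with $i\le K(j-1)$ telescope to $Kg(j-1-r)\ge K(P_r(v)-9/Q)$, and the remaining terms are nonnegative.
\end{myproof}

\begin{myproof} (of Lemma~\ref{lem:value})
For each $r,t,v$, inequality~\eqref{eq:second} gives $\beta^2\sigma^2\ge\Delta-e-2$. Hence
\[
\beta(1-\beta)\sigma^2\ \ge\ p(\beta)\beta^2\sigma^2\ \ge\ p(\beta)\Delta-2e-4 .
\]
Claim~\ref{clm:energy} holds for every sequence of pass rates, so we may apply it to the realized sequence of each phase. This gives
\[
\tr(MX)\ \ge\ \sum p(\beta)\Delta-2\sum e-7d^2nRT .
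\]
By Claims~\ref{clm:dual} and~\ref{clm:pay}, the first sum has expectation at least $nKR(\gamma-13/Q)$. By Lemma~\ref{lem:track}, the other two terms are $O(nL/Q)$ in expectation. Finally, $L=KR(1+1/Q)$.
\end{myproof}

\section{Running Time and General Graphs}\label{sec:general}

\subsection{Proof of Lemma~\ref{lem:time}}

In this subsection $d$ and $Q$ are constants. So $b$ and $R$ are constants, and $T$ and $L$ are $O(\log n)$.

\paragraph{The number of tokens.}
Counts are integers, so $\sum_v|y(v)|\le\|y\|^2$. By (I1), each color present at the start of round $t$ of phase $r$ has at most $\E\tr Y_{r,t-1}$ tokens in expectation. A round at most doubles this number and then adds $n$. Summed over all rounds, the expected number of tokens handled is therefore
\begin{equation}\label{eq:tokens}
O\big(bT(\E\tr X+nRT)\big)=O(bTnL)=O(n\log^2n),
\end{equation}
by Lemma~\ref{lem:track}. If we count in each round only the $2b$ colors that are due, the same calculation gives $O(bnL)=O(n\log n)$.

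\paragraph{Representation.}
A vertex stores its tokens as one string over $\{+,-,\#\}$. Each remaining color has a block that lists its tokens in unary and ends with $\#$. The blocks are ordered by due round. By~\eqref{eq:tokens}, the expected total length of these strings, over all vertices and rounds, is $O(n\log^2n)$.

Steps 1 and 3 of \Round are composed of the following operations. Each is performed in a linear number of steps by a finite automaton with a constant number of one-way tapes, one of which supplies random bits.
\begin{itemize}
\item \emph{Dealing} writes $d$ strings. For each block, it reads $\log_2d$ random bits to pick a port, and then advances the port cyclically.
\item \emph{Merging} combines two strings block by block. It drops pairs of opposite tokens and copies the rest. This is correct because all tokens in an input block have the same sign. A vertex performs at most $d$ merges in Step 1.
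\item \emph{Thinning} starts each block with a random counter in $\{0,\dots,Q-1\}$. It adds $Q\beta$ modulo $Q$ for each token, and copies the token when the counter wraps around. The new tokens are written as a separate string and merged in.
\end{itemize}

\paragraph{Table lookup.}
The next $k$ steps of such an automaton are determined by its state and the next $k$ symbols of each input tape. Take $k=\lceil c\log n\rceil$, with $c>0$ so small that there are $O(\sqrt n)$ possibilities. In time $O(\sqrt n\log n)$ we tabulate, for each of them, the new state, the head movements and the output. With strings packed into words, a run of $j$ steps then costs $O(1+j/\log n)$ time. There are $O(nRT)=O(n\log n)$ runs, with $O(n\log^2n)$ steps in total in expectation. So Steps 1 and 3 take expected time $O(n\log n)$.

Steps 2 and 4 read only the $2b$ blocks at the front of the string. Doing this symbol by symbol takes expected time $O(n\log n)$ in total. All counts are at most $n2^T$, so they fit in $O(1)$ words. The new load is found by increasing $\ell$ one unit at a time, which costs $O(L+RT)$ per vertex over the whole execution. The final random signs cost $O(bL)$ per vertex. This proves Lemma~\ref{lem:time}.\hfill$\Box$

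\medskip
Without the tables, the same implementation takes expected time $\poly(d,Q)\,n\log^2n$.

\subsection{Proof of Theorem~\ref{thm:main}}

We use a version of Trevisan's degree reduction~\cite{Tre01,Tre12}, and include its analysis for completeness. Let $w_v$ be the weighted degree of $v$ in $G$. We may assume that every $w_v$ is positive. Set $d=Q^2$.

\begin{center}
\fbox{\begin{minipage}{0.95\columnwidth}
\Sparsify\qquad{\bf Input:} Weighted graph $G$.\qquad{\bf Parameter:} $d$.
\begin{enumerate}\itemsep0pt
\item Make $k_v=\lceil nw_v/\sum_uw_u\rceil$ copies of each vertex $v$.
\item Draw $J=dn/4$ independent samples. For each, choose an edge $uv$ of $G$ with probability proportional to its weight, and join a random copy of $u$ to a random copy of $v$.
\item Delete all samples that touch a copy of degree greater than $d$. Output the resulting multigraph $H$.
\end{enumerate}
\end{minipage}}
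\end{center}

We run \Vote on $H$ and obtain a set $S$ of copies. Each vertex of $G$ then takes the side of one of its copies, chosen independently and uniformly. The graph $H$ has between $n$ and $2n$ vertices. Using prefix sums of the weights and binary search, \Sparsify takes time $O(m+dn\log n)$. With Lemma~\ref{lem:time}, this gives the time bound.

A sample touches a given copy with probability at most $2/n$. So, given one sample and one of its endpoints, the number of other samples at that endpoint is binomial with mean at most $d/2$. By Chebyshev's inequality, it reaches $d$ with probability at most $2/d$. Each sample is therefore deleted with probability at most $4/d$. Lifting an optimal cut of $G$ to the copies shows that
\[
\E\sdp(H)\ge J\big(\maxcut(G)-4/d\big).
\]

For a fixed set $S$ of copies, let $\val(S)$ be the probability that a sample crosses $S$. This is also the expected value of the cut of $G$ obtained from $S$. Let $c(S)$ be the number of samples that cross $S$, before deletions. Then $c(S)-J\val(S)$ is $(J/4)$-subgaussian. There are at most $2^{2n}$ sets $S$, so
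\[
\E\max_S\big(c(S)-J\val(S)\big)\le\sqrt{Jn\ln2}\le2J/\sqrt d .
\]
For the set $S$ returned by \Vote, Lemma~\ref{lem:quality} now gives
\[
\E\val(S)\ \ge\ \frac{\agw\,\E\sdp(H)-O(dn/Q)}J-\frac2{\sqrt d}\ \ge\ \agw\maxcut(G)-O(1/Q).
\]
Since $\maxcut(G)\ge1/2$, it suffices to take $Q=\Theta(1/\eps)$.\hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:rounds}}

For the upper bound, round $d$ up to a power of two and run \Vote on the graph itself with $Q=\Theta(d/\eps)$. There are at least $n/2$ edges, so $\sdp(H)\ge n/4$, and Lemma~\ref{lem:quality} gives the ratio. There are $RT=O(\log n)$ rounds. The only messages are the dealt strings, whose expected total length is $O(n\log^2n)$.

For the lower bound, take a prime $q\equiv1\pmod4$ with $\sqrt q/(q+1)<\delta$, and let $d=q+1$. Lubotzky, Phillips and Sarnak~\cite{LPS88} construct infinitely many $d$-regular graphs $\Gamma$ with girth $\Omega(\log|V(\Gamma)|)$ and least adjacency eigenvalue at least $-2\sqrt q$. The eigenvalue bound gives $\maxcut(\Gamma)\le1/2+\sqrt q/d<1/2+\delta$.

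Compare two disjoint copies of $\Gamma$ with the bipartite double cover of $\Gamma$, both with port numbers inherited from $\Gamma$. Suppose an algorithm uses $t$ rounds, where $2t+2$ is less than the girth. Corresponding edges of the two graphs have the same port-numbered tree as their radius-$t$ neighborhood, so they are cut with the same probability. The expected value of the cut is thus below $1/2+\delta$ on both graphs. But the double cover has a cut of value $1$.\hfill$\Box$

\section{Conclusions and Further Work}

Random walks with annihilation and tolls match the Goemans--Williamson ratio up to any constant $\eps$, in time $O(m+n\log n)$. We have not been able to reach time $O(m+n)$ on sparse graphs. Theorem~\ref{thm:rounds} rules this out for local algorithms that update every vertex in every round, but it says nothing about general sequential algorithms.

We use $\Theta(\log n)$ colors only to keep the tolls independent of the tokens that they act on. Would a constant number suffice? If so, the $O(n\log n)$ bound would need no table lookup. We have also made no attempt to optimize the dependence on $\eps$, and our parameters are far too large for practical use.

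\end{document}
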